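\documentclass[12pt]{amsart}
\usepackage{amssymb,mathtools,enumitem}
\usepackage[centering,width=6in]{geometry}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}
\numberwithin{equation}{section}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\one}{{\mathbf 1}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\sgn}{sgn}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{question}{Question}[section]

\title{Steinhaus sets have infinite outer measure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Jackson and Mauldin constructed a set that meets every congruent copy of $\Z^2$ in exactly one point, but the known restrictions on the size of such a set assume measurability or topological regularity. We remove these assumptions and prove that every such set has infinite Lebesgue outer measure. In particular, none is bounded. We deduce this from an uncertainty principle for common tiling functions: for $d\ge2$, no nonzero nonnegative integrable function that vanishes outside a set of finite measure tiles with all rotations of $\Z^d$. We also show that the lower bound $N^{1/d}$ of Kolountzakis and Wolff for the diameter of a common tile of $N$ lattices holds for arbitrary common transversals, and that transversals attain it.
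\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
\subsection{The Steinhaus tiling problem}
A \emph{Steinhaus set} is a subset of the plane that contains exactly one point of each congruent copy of $\Z^2$. Steinhaus asked in the 1950s whether there is one, and Jackson and Mauldin \cite{JM,JMsurvey} proved that there is. Their construction is a transfinite induction.

How small can such a set be? Sierpi\'nski \cite{Sie} showed that a bounded Steinhaus set is neither open nor closed. Croft \cite{Croft} and Beck \cite{Beck} showed that it is not measurable. Following work of Kolountzakis \cite{Kol96}, Kolountzakis and Wolff \cite{KW} proved that a measurable Steinhaus set $E$ would satisfy $\int_E|x|^\alpha\,dx=\infty$ for all $\alpha>46/27$. The existence of a measurable one is recorded as open in \cite{GK,Lai}. For $\Z^d$ with $d\ge3$ there is no measurable solution \cite{KW,KPd}; see \cite{GM} for the set-theoretic problem when $d=3$.

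All of these results assume some regularity of the set, and the sets of Jackson and Mauldin come with none. We know of no earlier argument that excludes even a bounded Steinhaus set.

\subsection{Lattices and tiling functions}
Lattices have full rank throughout. We write $e(t)=e^{2\pi it}$ and $\widehat f(\xi)=\int f(x)e(-x\cdot\xi)\,dx$. The Lebesgue measure of $E$ is $|E|$, and $B_R$ is the open ball of radius $R$ about the origin. The notation $a\lesssim b$ means $a\le Cb$ for a constant $C$.

A function $f\in L^1(\R^d)$ \emph{tiles} with a lattice $\Lambda$ at level $\ell$ if $\sum_{\lambda\in\Lambda}f(x+\lambda)=\ell$ for almost every $x$. We allow $\ell=0$. Tiling is equivalent to the vanishing of $\widehat f$ on $\Lambda^*\setminus\{0\}$, where $\Lambda^*$ is the dual lattice. We call $f$ a \emph{Steinhaus function} if it tiles with $\rho\Z^d$ for every $\rho\in\mathrm{SO}(d)$. Equivalently,
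\begin{equation}\label{zeros}
\widehat f(\xi)=0\quad\text{whenever }|\xi|=|\lambda|\text{ for some }\lambda\in\Z^d\setminus\{0\}.
\end{equation}
Such functions are plentiful, since it is enough that $\widehat f$ be supported in $B_1$. We measure the size of the support of $f$ by the measure of
\[
\Sigma_f=\{x:f(x)\ne0\},
\]
without taking a closure.

\subsection{Common tiles with small support}
Let $\Lambda_1,\dots,\Lambda_N\subseteq\R^d$ be lattices of volume $1$ with pairwise trivial intersections. Kolountzakis and Wolff \cite{KW} proved that if $f\in L^1(\R^d)$ tiles with each of them at a nonzero level, then
\begin{equation}\label{KW}
\diam\supp f\ge c_dN^{1/d}.
\end{equation}
Answering a question of Kolountzakis and Papageorgiou \cite{KPg}, Lai \cite{Lai} constructed families for which a nonnegative function attains this order. There is no similar bound for the measure of the support. Indeed, if the sum of the dual lattices is direct, then the indicator function of a set of measure $1$ is a common tile, however large $N$ is \cite{Kol97}. This leads to the following question about the full family of rotations.

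\begin{question}\label{q}
Can a nonzero Steinhaus function vanish outside a set of finite measure? Can a Steinhaus set, not assumed to be measurable, be contained in a set of finite measure?
\end{question}

\subsection{Main results}
Our first theorem answers the second part of Question \ref{q}.

\begin{theorem}\label{sets}
Let $d\ge2$, let $\ell$ be a positive integer, and let $S$ be an arbitrary subset of $\R^d$. Suppose that, for almost every $\rho\in\mathrm{SO}(d)$, almost every translate of $\rho\Z^d$ contains exactly $\ell$ points of $S$. Then $S$ has infinite Lebesgue outer measure. In particular, every Steinhaus set in the plane has infinite outer measure and is unbounded.
\end{theorem}

A measurable $S$ would have measure $\ell$, so the nonexistence of measurable solutions is a special case. The general statement needs more, because a nonmeasurable $S$ gives rise to a tiling function that need not be an indicator function. We therefore prove an uncertainty principle for functions. It resembles the theorem of Benedicks \cite{Ben} and Amrein and Berthier \cite{AB}, except that $\widehat f$ is required to vanish only on the null set \eqref{zeros}.

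\begin{theorem}\label{functions}
Let $f\in L^1(\R^d)$ be a Steinhaus function with $|\Sigma_f|<\infty$. Then $f=0$ in each of the following cases.
\begin{enumerate}[label=\textup{(\roman*)}]
\item $d\ge3$.
\item $d=2$, $f\in L^2(\R^2)$, and $|\Sigma_f\setminus B_R|=O(R^{-\alpha})$ for some $\alpha>0$.
\item $d=2$ and $f\ge0$.
\end{enumerate}
\end{theorem}

Case (iii) is the main one. We do not know whether the conclusion holds in the plane for signed functions with no condition on the tail of $\Sigma_f$.

The passage from sets to functions applies to finite families too. A \emph{common transversal} of several lattices is a set that contains exactly one point of every coset of each of them.

\begin{theorem}\label{finite}
Let $d\ge2$ and $N\ge2$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item Every common transversal of $N$ lattices of volume $1$ in $\R^d$ with pairwise trivial intersections has diameter at least $c_dN^{1/d}$.
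\item There are $N$ lattices of volume $1$ in $\R^d$ whose sum is direct and which have a common transversal of diameter at most $C_dN^{1/d}$.
\end{enumerate}
\end{theorem}

Part (ii) is a version of Lai's theorem for sets; we do not claim that the transversal is measurable. Almost every $N$-tuple of rotations of a given lattice has pairwise trivial intersections. Hence part (i) shows that no lattice in $\R^d$, $d\ge2$, has a bounded Steinhaus set.

We outline the proofs. An invariant extension of the Lebesgue integral, as in Banach \cite{Banach}, turns $S$ into a nonnegative Steinhaus function. In cases (i) and (ii) of Theorem \ref{functions}, the Steinhaus functions of level $0$ supported in a given set are eigenfunctions of a compact operator, and the translation argument of \cite{AB} gives a contradiction. The identity behind case (i) is of the kind used in \cite{KW,Kov}. In case (iii) we show that the tail condition of (ii) holds automatically. A determinant identity forces each distant point of $\Sigma_f$ to share many lattice copies with points outside a fixed finite configuration. A bilinear estimate for circular averages then shows that this is possible only if the tail decays polynomially. That estimate uses a sieve majorant for sums of two squares, built with ideas from \cite{Erdos,Shiu,Mat,RR,GT}, and a decomposition by denominators in the manner of Bourgain \cite{Bou}.

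\section{The Proofs of Theorems \ref{sets} and \ref{finite}}

\begin{lemma}\label{transfer}
Let $S\subseteq\Sigma\subseteq\R^d$, where $\Sigma$ is measurable and $|\Sigma|<\infty$. There is a measurable function $f$ with $0\le f\le\one_\Sigma$ that has the following property. If almost every translate of a lattice $\Lambda$ contains exactly $\ell$ points of $S$, then $f$ tiles with $\Lambda$ at level $\ell$.
\end{lemma}

\begin{proof}
On the space of all bounded real functions with bounded support, the upper Lebesgue integral is sublinear. By the Hahn--Banach theorem, there is a linear functional $J_0$ lying between the lower and the upper integral. Let $J(u)$ be the value of an invariant mean of the discrete abelian group $\R^d$ on the bounded function $a\mapsto J_0(u(\cdot+a))$. Then $J$ is linear and translation invariant, and it still lies between the lower and the upper integral.

On bounded measurable sets, $E\mapsto J(\one_{S\cap E})$ is finitely additive and lies between $0$ and $|E\cap\Sigma|$. It is therefore countably additive and equals $\int_Ef$ for some $f$ with $0\le f\le\one_\Sigma$.

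Let $\Lambda$ be as in the statement and let $E$ be bounded and measurable. For almost every $x\in E$,
\[
0\le\ell-\sum_{\lambda\in\Lambda,\,|\lambda|\le L}\one_S(x+\lambda)\le\sum_{\lambda\in\Lambda,\,|\lambda|>L}\one_\Sigma(x+\lambda).
\]
Multiplying by $\one_E$ and using the properties of $J$, we get
\[
0\le\ell|E|-\sum_{|\lambda|\le L}\int_Ef(x+\lambda)\,dx\le\sum_{|\lambda|>L}|\Sigma\cap(E+\lambda)|.
\]
The right side tends to $0$ as $L\to\infty$, because $|\Sigma|<\infty$. Since $E$ is arbitrary, $f$ tiles at level $\ell$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sets}]
If $S$ has finite outer measure, Lemma \ref{transfer} gives an integrable $f\ge0$ with $|\Sigma_f|<\infty$ that tiles with almost every $\rho\Z^d$ at level $\ell>0$. Since $\widehat f$ is continuous, \eqref{zeros} holds. This contradicts Theorem \ref{functions}, which is proved in Section \ref{sec3}.
\end{proof}

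\begin{proof}[Proof of Theorem \ref{finite}]
For (i), we may assume that the transversal is bounded. Apply Lemma \ref{transfer} with $\Sigma$ equal to its closure, and use \eqref{KW}.

For (ii), we combine a zero-sum condition, in the spirit of \cite{Kol97}, with a rescaling as in \cite{Lai}. Choose $u_i,v_i\in(0,1/N)^{d-1}$, $1\le i\le N$, whose coordinates together with $1$ are linearly independent over $\Q$. Let $\Lambda_i$ consist of the points
\[
\lambda_i=(x_i,y_i),\qquad x_i=a_i+u_i\cdot b_i,\quad y_i=b_i+x_iv_i,\qquad a_i\in\Z,\ b_i\in\Z^{d-1}.
\]
This lattice has volume $1$. If $\sum\lambda_i=0$, then the first coordinate shows that all $b_i$ vanish, and the others show that all $a_i$ vanish. So the sum $\Gamma=\sum\Lambda_i$ is direct.

Choose one representative $w$ of each coset of $\Gamma$, inside the standard fundamental parallelotope of $\Lambda_1$. Let $S$ consist of the points $w+\sum\lambda_i$ for which
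\[
\sum_i\lfloor x_i\rfloor=0,\qquad \sum_ib_i=-\Big\lfloor\sum_i\lfloor x_i\rfloor v_i\Big\rfloor,
\]
with integer parts taken coordinatewise. Fix $w$ and all $\lambda_j$ with $j\ne i$. The first equation determines $\lfloor x_i\rfloor$, the second then determines $b_i$, and these determine $a_i$. Hence $S$ is a common transversal. For its points, $\sum x_i\in[0,N)$ and $\sum y_i\in[0,2)^{d-1}$. It remains to apply the linear map $N^{1/d}\operatorname{diag}(N^{-1},1,\dots,1)$, which has determinant $1$.
\end{proof}

\section{The Proof of Theorem \ref{functions}}\label{sec3}

\subsection{Translates of a tile}
The following is the argument of Amrein and Berthier \cite{AB}.

\begin{lemma}\label{translates}
Let $a\ge0$ and $w(x)=(1+|x|)^a$. Let $f$ be a nonzero Steinhaus function with $\int_{\Sigma_f}w<\infty$. There are a set $\Sigma$ with $\int_\Sigma w<\infty$ and infinitely many linearly independent Steinhaus functions of level $0$ that vanish outside $\Sigma$. Each is a difference of two translates of $f$.
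\end{lemma}

\begin{proof}
Translation is continuous in $L^1(w\,dx)$. So there are distinct nonzero vectors $a_j$ such that the integral of $w$ over $(\Sigma_f+a_j)\setminus\Sigma_f$ is at most $2^{-j}$. Take $\Sigma=\Sigma_f\cup\bigcup_j(\Sigma_f+a_j)$ and $h_j=f(\cdot-a_j)-f$. The functions $\widehat h_j(\xi)=(e(-a_j\cdot\xi)-1)\widehat f(\xi)$ are linearly independent, since $\widehat f\ne0$ on an open set.
\end{proof}

\subsection{Circles with integer squared radii}
From here until Section \ref{end} we work in the plane. Let $\rho_\theta$ be the rotation by $\theta$, and let $r(n)$ be the number of $\lambda\in\Z^2$ with $|\lambda|^2=n$. Define
\[
Tu(x)=\frac1{2\pi}\int_0^{2\pi}\sum_{\lambda\in\Z^2\setminus\{0\}}u(x+\rho_\theta\lambda)\,d\theta.
\]
Thus $T$ is convolution with the measure $\pi^{-1}\sum_{n\ge1}r(n)\delta(|x|^2-n)$, where $\delta(|x|^2-n)$ is the uniform measure of mass $\pi$ on the circle of radius $\sqrt n$.

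Write $q(t)$ for the denominator of $t\in\Q$. Suppose that $\nu(n)=\sum_{t\in\Q/\Z}c_te(tn)$ is a finite sum. Poisson summation gives, as distributions on $\R^2\setminus\{0\}$,
\begin{equation}\label{poisson}
\sum_{n\ge1}\nu(n)\delta(|x|^2-n)=\sum_{t\in\Q}c_te(t|x|^2).
\end{equation}
Fix a smooth $\psi\ge0$, supported in $[1/2,2]$, such that $\sum_N\psi(s/N)=1$ for $s\ge1$. Here and below $N$ runs over $1,2,4,\dots$.

\begin{lemma}\label{high}
For each $\delta>0$ there is $c(\delta)\in(0,1)$ with the following property. If $K\ge N^\delta$ and $t_0\in\R$, then the finite measure
\[
\mu=\psi(|x|^2/N)\sum_{t\in t_0+\Z,\ |t|>K}e(t|x|^2)
\]
satisfies $\|\widehat\mu\|_\infty\lesssim_\delta K^{-c(\delta)}$.
\end{lemma}

\begin{proof}
Let $\Psi(x)=\psi(|x|^2)$ and $M=|\xi|/\sqrt N$. By Fourier inversion for $\Psi$, the Fourier transform at $\xi$ of the term indexed by $t$ is
\[
\frac{i}{2t}\,e\Big(-\frac{|\xi|^2}{4t}\Big)\int\widehat\Psi(\zeta)\,e\Big(\frac{\zeta\cdot\xi}{2t\sqrt N}-\frac{|\zeta|^2}{4tN}\Big)d\zeta
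=\frac{i}{2t}\,e\Big(-\frac{M^2N}{4t}\Big)\psi\Big(\frac{M^2}{4t^2}\Big)+O\Big(\frac1{t^2}\Big).
\]
The errors sum to $O(1/K)$. The main terms vanish unless $M/3\le|t|\le M$, so we may assume $M>K$. By partial summation, their sum is $O(M^{-1})$ times the largest sum of $e(-M^2N/4t)$ over the points of $t_0+\Z$ in a subinterval of that range.

Write $N=M^\tau$, where $0\le\tau\le1/\delta$. Put $j=\lceil\tau+3/2\rceil\ge2$ and $J=2^{j-1}$. The $j$-th derivative of the phase has order $L=M^{1-j}N\in[M^{-3/2},M^{-1/2}]$. Van der Corput's derivative tests \cite[Theorems 5.9, 5.11 and 5.13]{Tit} bound the sum by a constant times
\[
ML^{1/(2J-2)}+M^{1-2/J}L^{-1/(2J-2)}\le2M^{1-1/(4J)}.
\]
Since $J$ is bounded in terms of $\delta$, the lemma follows.
\end{proof}

\subsection{A majorant for sums of two squares}
When $\Sigma_f$ has no known rate of decay, we cannot afford to lose any unbounded factor in estimating $r(n)$. The next lemma replaces $r(n)$ by a function with bounded mean and a short Fourier expansion.

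\begin{lemma}\label{majorant}
Let $0<\delta<1$ and let $X$ be large in terms of $\delta$. There is a nonnegative function $\nu(n)=\sum_{t\in\Q/\Z}c_te(tn)$ on $\Z$ such that $\nu(n)\ge r(n)$ for $1\le n\le X$,
\[
c_t=0\ \text{ if }q(t)>X^\delta,\qquad\text{and}\qquad|c_t|\lesssim_\delta q(t)^{-99/100}.
\]
\end{lemma}

\begin{proof}
Constants may depend on $\delta$. Put $\epsilon=1/300$.

\textbf{Step 1}: We recall the Selberg sieve in the form used in \cite{RR,GT}. Let $\mathfrak c_q$ be the Ramanujan sum, and let $\mu$ and $\varphi$ be the M\"obius and Euler functions. For $z\ge2$ put
\[
G=\sum_{q\le z}\frac{\mu^2(q)}{\varphi(q)}\ge\log z,\qquad
\beta_z(n)=\frac1{G^2}\Big(\sum_{q\le z}\frac{\mu(q)}{\varphi(q)}\mathfrak c_q(n)\Big)^2.
\]
Then $\beta_z\ge0$, and $\beta_z(n)=1$ if $n$ has no prime factor $p\le z$. Expand the square using $\mathfrak c_p^2=(p-1)+(p-2)\mathfrak c_p$. A pair $(q_1,q_2)$ contributes to $\mathfrak c_q$ only if $q_1=gb_1b_3$, $q_2=gb_2b_3$ and $q=b_1b_2b_3$, with pairwise coprime factors. Its contribution then has modulus at most $1/(G^2\varphi(g)\varphi(q))$. Summing over $g$ and over the factorizations of $q$, we find that the Fourier coefficient of $\beta_z$ at a fraction with denominator $q$ is $O(q^{\epsilon-1}/\log z)$. It vanishes if $q>z^2$.

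\textbf{Step 2}: We factor $n$ as in \cite{Erdos,Shiu}. The function $r_0=r/4$ is multiplicative, with $r_0(p^k)\le k+1$ and $r_0(p)=1+\chi_4(p)$, where $\chi_4$ is the nontrivial character modulo $4$. Put
\[
D=X^{\delta/2},\qquad y_j=D^{2^{-j}},\qquad\sigma_j=\frac{10}{\delta\log y_j}\qquad(j\ge0).
\]
Fix a constant $y_*\ge4$ such that $\sigma_j\le\epsilon$ whenever $y_j>y_*$. Put $c=1/(6y_*)$, and define
\begin{align*}
\nu_1(n)&=\sum_{j:\,y_j>y_*}\exp(-2^j)\sum_{a}r_0(a)a^{\sigma_j}\one_{a\mid n}\,\beta_{\sqrt{y_j}}(n/a),\\
\nu_2(n)&=D^{c\epsilon}\sum_{D^c\le s\le D}\one_{s^2\mid n}.
\end{align*}
Here $a$ runs over the positive integers $a\le D$ with no prime factor larger than $y_j$. We claim that $r_0(n)\lesssim\nu_1(n)+\nu_2(n)$ for $1\le n\le X$.

List the prime powers that exactly divide $n$ in increasing order of the primes. Let $a$ be the product of the longest initial segment whose product is at most $D$. Let $b=n/a$, and let $p$ be the least prime factor of $b$, with $p=\infty$ if $b=1$. Then $r_0(n)=r_0(a)r_0(b)$ and $r_0(b)\le\exp(\log X/\log p)$.

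If $p>D^{1/2}$, then $r_0(b)\lesssim1$, and the term $j=0$ of $\nu_1$ suffices.

If $y_*<p\le D^{1/2}$ and $a>D^{1/2}$, take $j\ge1$ with $\sqrt{y_j}<p\le y_j$. Then $r_0(b)\le\exp(4\cdot2^j/\delta)$ and $a^{\sigma_j}\ge\exp(5\cdot2^j/\delta)$, so the term with this $j$ suffices.

There remain two cases. If $p\le D^{1/2}$ and $a\le D^{1/2}$, then the power of $p$ in $n$ exceeds $D^{1/2}$. If $p\le y_*$ and $a>D^{1/2}$, then some prime power dividing $a$ exceeds $D^{1/(2y_*)}$. In both cases $n$ is divisible by a prime power $p_1^k>D^{3c}$ with $p_1\le D^{1/2}$ and $k\ge2$. The least power $s$ of $p_1$ with $s\ge D^c$ satisfies $s\le D$ and $s^2\mid n$. So $r_0(n)\lesssim D^{c\epsilon}\le\nu_2(n)$ by the divisor bound. This proves the claim.

\textbf{Step 3}: We estimate the Fourier coefficients at a fraction $t$ with denominator $q$. They vanish if $q>D^2=X^\delta$. The coefficient of $\one_{a\mid n}\beta_z(n/a)$ at $t$ is $1/a$ times that of $\beta_z$ at $at$. So it is $O\big((q,a)a^{-1}q^{\epsilon-1}/\log z\big)$. For $y=y_j>y_*$ and $\sigma=\sigma_j$,
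\[
\sum_ar_0(a)(q,a)a^{\sigma-1}\le\prod_{p\le y}\sum_{k\ge0}r_0(p^k)(q,p^k)p^{k(\sigma-1)}\lesssim q^{2\epsilon}\log y.
\]
Indeed, for $q=1$ the product is $O(\log y)$ by Mertens' estimates, because $p^\sigma=1+O(\log p/\log y)$. A prime with $p^v\,\|\,q$ multiplies it by at most $O((v+1)^2p^{v\sigma})$. Hence the coefficient of $\nu_1$ is $O(q^{3\epsilon-1})$.

Let $q_*\ge\sqrt q$ be the least positive integer whose square is divisible by $q$. The coefficient of $\nu_2$ is at most $\sum_{q_*\mid s}s^{\epsilon-2}\lesssim q^{\epsilon-1}$. A constant multiple of $\nu_1+\nu_2$ therefore has all the required properties.
\end{proof}

\subsection{Distant sets seen from a fixed disc}
Put
\[
\eta=\frac1{50},\qquad\mathcal A(R)=\{z\in\R^2:R/2\le|z|\le2R^{1+\eta}\}.
\]
Fix a disc $B$ and a real $\chi\in C_c^\infty(\R^2)$ equal to $1$ on $B$. In this subsection constants may depend on $\chi$, and $R$ is large. Define
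\[
I_{t,t'}(z,z')=\int\chi^2(x)\,e\big(t|x-z|^2-t'|x-z'|^2\big)\,dx.
\]
Up to a unimodular factor, this is the Fourier transform of $\chi^2(x)e((t-t')|x|^2)$ at $2(tz-t'z')$. Hence
\begin{equation}\label{nonstat}
I_{t,t'}(z,z')=O(R^{-100})\quad\text{if }|t|,|t'|\le R^{1/20}\text{ and }|tz-t'z'|>R^{1/2}.
\end{equation}

\begin{lemma}\label{linear}
Let $c_t$, $t\in\Q$, satisfy $|c_t|\le q(t)^{-99/100}$ and vanish unless $0<|t|\le R^{1/20}$ and $q(t)\le R^{1/20}$. Let $Z\subseteq\mathcal A(R)$ have measure $m\le1$, and put
\[
u(x)=\sum_tc_t\int_Ze(t|x-z|^2)\,dz.
\]
Then $\|\chi u\|_2\lesssim m^{9/16}$.
\end{lemma}

\begin{proof}
Put $\epsilon=1/100$. For integer powers of two $Q\ge1$ and $K$, let $\mathcal T$ be the set of $t$ with $c_t\ne0$, $Q\le q(t)<2Q$ and $K\le|t|<2K$. Let $u_{\mathcal T}$ be the corresponding part of $u$. If $\mathcal T$ is nonempty, then $K>1/(4Q)$ and $K,Q\le R^{1/20}$. Also $\#\mathcal T\lesssim KQ^2$. We shall prove
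\begin{align}
\|\chi u_{\mathcal T}\|_2^2&\lesssim Q^{2\epsilon}K^{-1}m,\label{a}\\
\|\chi u_{\mathcal T}\|_2^2&\lesssim Q^{2\epsilon}Km^2,\label{b}\\
\|\chi u_{\mathcal T}\|_2^2&\lesssim Q^{2\epsilon-1/7}(K+K^{-1/2})m^{3/2}.\label{c}
\end{align}
Take the geometric mean, with weights $3/4$ and $1/4$, of \eqref{a} and \eqref{c} if $K\ge1$, and of \eqref{b} and \eqref{c} if $K<1$. This gives
\[
\|\chi u_{\mathcal T}\|_2^2\lesssim Q^{-1/70}\min(K,K^{-1})^{1/2}m^{9/8},
\]
and the lemma follows by summing the square roots over $Q$ and $K$.

\textbf{Step 1}: For any functions $h_t\in L^2$ supported in $\supp\chi$,
\begin{equation}\label{orth}
\int_{\mathcal A(R)}\Big|\sum_{t\in\mathcal T}\int h_t(x)e(t|x-z|^2)\,dx\Big|^2dz\lesssim K^{-2}\sum_{t\in\mathcal T}\|h_t\|_2^2.
\end{equation}
To see this, majorize $\one_{\mathcal A(R)}$ by a smooth function $0\le\omega\le1$, supported in $R/4\le|z|\le4R^{1+\eta}$, whose derivatives of order $k$ are $O(R^{-k})$. Expand the square. By Plancherel's theorem, the diagonal term indexed by $t$ is at most $|2t|^{-2}\|h_t\|_2^2$. If $t\ne t'$, then $|t-t'|\ge R^{-1/10}$. For $x,x'\in\supp\chi$, the phase $t|x-z|^2-t'|x'-z|^2$ then equals $(t-t')|z-w|^2$ plus a constant, where $|w|\lesssim R^{3/20}$. Repeated integration by parts in $z$ shows that the off-diagonal term is $O(R^{-100}\|h_t\|_2\|h_{t'}\|_2)$. This proves \eqref{orth}.

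Taking $h_t=c_t\chi h$ and using duality and the Cauchy--Schwarz inequality on $Z$, we get $\|\chi u_{\mathcal T}\|_2^2\lesssim mK^{-2}\sum_{t\in\mathcal T}|c_t|^2$. This gives \eqref{a}.

\textbf{Step 2}: Group the pairs $(t,t')\in\mathcal T^2$ by the ratio $\gamma=t/t'$, so that
\[
\|\chi u_{\mathcal T}\|_2^2=\sum_\gamma\int_Z\int_Z\mathcal K_\gamma(z,z')\,dz'\,dz,\qquad
\mathcal K_\gamma=\sum_{t':\ t',\gamma t'\in\mathcal T}c_{\gamma t'}\overline{c_{t'}}\,I_{\gamma t',t'}.
\]
Write $\gamma=w/v$ in lowest terms, with $v\ge1$ and $|w|<2v$. We claim that $\mathcal K_\gamma$ has $O(KQ^2v^{-1/3})$ terms. Indeed, if $t'=a/q$ in lowest terms, then $\gamma t'$ has denominator $vq/((w,q)(v,a))$. This is less than $2Q\le2q$, so $(w,q)$ or $(v,a)$ exceeds $\sqrt{v/2}$. Since $1\le q<2Q$ and $0<|a|<4KQ$, the claim follows from the divisor bound for $w$ and $v$.

Fix $z,z'\in\mathcal A(R)$. If $|\gamma t'z-t'z'|\le R^{1/2}$, then $|\gamma z-z'|\le R^{11/20}$. Two ratios with this property differ by at most $4R^{-9/20}$. But all our ratios have denominators at most $R^{3/20}$, so distinct ones differ by at least $R^{-3/10}$. By \eqref{nonstat}, all the $\mathcal K_\gamma(z,z')$ but one are therefore negligible. Consequently, for $1\le V\le Q$,
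\begin{equation}\label{large}
\sum_{\gamma:\ v\ge V}|\mathcal K_\gamma(z,z')|\lesssim Q^{2\epsilon}KV^{-1/3}.
\end{equation}
The choice $V=1$ proves \eqref{b}.

\textbf{Step 3}: Fix $\gamma$ and $z$. Apply \eqref{orth} to $\overline{\mathcal K_\gamma(z,\cdot)}$, with $h_{t'}(x)=\overline{c_{\gamma t'}}\,c_{t'}\chi^2(x)e(-\gamma t'|x-z|^2)$ if $\gamma t'\in\mathcal T$ and $h_{t'}=0$ otherwise. We obtain
\[
\|\mathcal K_\gamma(z,\cdot)\|_{L^2(\mathcal A(R))}\lesssim K^{-1/2}Q^{2\epsilon-1}.
\]
There are $O(V^2)$ ratios with $v<V$, so together they contribute $O(V^2K^{-1/2}Q^{2\epsilon-1}m^{3/2})$. Combining this with \eqref{large} for $V=Q^{3/7}$ gives \eqref{c}.
\end{proof}

\begin{proposition}\label{bilinear}
There is $c>0$ such that the following holds for $R\ge R'$ and $R'$ sufficiently large. If $Z\subseteq\mathcal A(R)$ and $Z'\subseteq\mathcal A(R')$ have measures $m,m'\le1$, then
\[
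\int_BT\one_Z\cdot T\one_{Z'}\lesssim mm'+R^{-c}+(mm')^{9/16}.
\]
The last term may be omitted if $R'\le R^{1-4\eta}$.
\end{proposition}

\begin{proof}
Let $c_1=c(\eta/4)$ be as in Lemma \ref{high}. Apply Lemma \ref{majorant} with $X=R^3$ and $\delta=\eta c_1/24$, so that all denominators are at most $D=R^{\eta c_1/8}$. Let $F$ be the convolution of $\one_Z$ with the measure \eqref{poisson}. For $x\in\supp\chi$ and $z\in Z$ we have $1\le|x-z|^2\le R^3$, so $0\le T\one_Z\le F$ on $\supp\chi$.

Insert the factor $\sum_{N\le2R^3}\psi(|x-z|^2/N)=1$. For any $K\ge R^\eta$ we obtain, on $\supp\chi$,
\begin{equation}\label{split}
F=c_0m+u+E,\qquad u(x)=\sum_{0<|t|\le K}c_t\int_Ze(t|x-z|^2)\,dz.
\end{equation}
Here $E$ is a sum of $O(D^2\log R)$ convolutions of $\one_Z$ with bounded multiples of measures from Lemma \ref{high}. Thus $\|E\|_2\lesssim K^{-c_1/2}$. Taking $K=R^\eta$ and using Lemma \ref{linear}, we see that $\|\chi F\|_2\lesssim1$. Integration by parts gives $\int\chi^2(x)e(t|x-z|^2)\,dx=O((|t|R)^{-3})$ for $z\in Z$. So, for every $K$,
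\begin{equation}\label{mean}
\Big|\int\chi^2u\Big|\lesssim mD^4R^{-3}\le m.
\end{equation}

Define $F'$ in the same way from $Z'$ and $R'$. Decompose both $F$ and $F'$ as in \eqref{split}, using the \emph{same} cutoff $K=R^\eta$. The terms containing $E$ or $E'$ contribute $O(R^{-\eta c_1/2})$ to $\int\chi^2FF'$, because $\|\chi F\|_2,\|\chi F'\|_2\lesssim1$. By \eqref{mean} and its analogue for $u'$,
\[
\int\chi^2FF'\lesssim mm'+R^{-\eta c_1/2}+\Big|\int\chi^2u\,\overline{u'}\Big|.
\]
If $R'>R^{1-4\eta}$, then $K\le(R')^{1/20}$. Lemma \ref{linear} applies to both $u$ and $u'$, and the last term is $O((mm')^{9/16})$. If $R'\le R^{1-4\eta}$, then in every term of $u\overline{u'}$ we have $|tz|\ge R^{1-\eta}/2$ and $|t'z'|\le2R^{1-2\eta}$. By \eqref{nonstat}, the last term is then $O(R^{-10})$.
\end{proof}

\subsection{The support of a nonnegative tile}

\begin{proposition}\label{decay}
Let $f\ge0$ be a Steinhaus function of level $1$ in the plane with $|\Sigma_f|<\infty$. Then $|\Sigma_f\setminus B_R|=O(R^{-\alpha})$ for some $\alpha>0$.
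\end{proposition}

\begin{proof}
We may take $f$ to be Borel. Write $\Sigma=\Sigma_f$. For a Borel set $Z$ and a finite set $A\subseteq\Z^2$, put
\[
n_Z(x,\theta)=\sum_{\lambda\in\Z^2}\one_Z(x+\rho_\theta\lambda),\qquad
n^A(x,\theta)=\sum_{\lambda\in\Z^2\setminus A}\one_\Sigma(x+\rho_\theta\lambda).
\]
The function $n_\Sigma$ is locally integrable, and there are only countably many sets $A$. So we can fix a nonempty $A=\{\lambda_1,\dots,\lambda_k\}$ and a Lebesgue point $(x_*,\theta_*)$ of $n^A$ at which $n^A=0$.

\textbf{Step 1}: \emph{A determinant identity.} For almost every $(x,\theta)$,
\[
\Delta(x,\theta):=\sum_{\lambda\notin A}f(x+\rho_\theta\lambda)=1-\sum_{l=1}^kf(x+\rho_\theta\lambda_l).
\]
Given angles $\theta_0,\dots,\theta_k$ and a permutation $\sigma$ of $\{0,\dots,k\}$, put
\[
t_\sigma=\sum_{l=1}^k\big(\rho_{\theta_{\sigma(l)}}-\rho_{\theta_l}\big)\lambda_l.
\]
The point $x+t_\sigma+\rho_{\theta_{\sigma(0)}}\lambda_l$ does not change when the values $\sigma(0)$ and $\sigma(l)$ are exchanged. Also $\sum_\sigma\sgn\sigma=0$. Hence, for almost every $(x,\theta_0,\dots,\theta_k)$,
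\[
\sum_\sigma\sgn(\sigma)\,\Delta\big(x+t_\sigma,\theta_{\sigma(0)}\big)=0.
\]
Since $f\ge0$, we have $\Delta\ne0$ exactly where $n^A\ge1$. This is the only use of positivity. It follows that, almost everywhere,
\begin{equation}\label{partner}
n^A(x,\theta_0)\ge1\quad\Longrightarrow\quad\sum_{\sigma\ne\mathrm{id}}n^A\big(x+t_\sigma,\theta_{\sigma(0)}\big)\ge1.
\end{equation}

\textbf{Step 2}: \emph{Averaging.} Let $\varepsilon>0$ be small. Let $x,\theta_0,\dots,\theta_k$ be independent random variables with smooth densities, chosen as follows. The point $x$ lies within $\varepsilon$ of $x_*$ and has density $O(\varepsilon^{-2})$. The angle $\theta_l$ lies in $\theta_*+[2l\varepsilon,(2l+1)\varepsilon]$ and has density $O(\varepsilon^{-1})$. Then $(x+t_\sigma,\theta_{\sigma(0)})$ lies within $O_A(\varepsilon)$ of $(x_*,\theta_*)$ and has density $O(\varepsilon^{-3})$. By the choice of the Lebesgue point, for small $\varepsilon$,
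\begin{equation}\label{quarter}
\sum_{\sigma\ne\mathrm{id}}\E\,n^A\big(x+t_\sigma,\theta_{\sigma(0)}\big)\le\frac14.
\end{equation}
The permutations $\sigma\ne\mathrm{id}$ are of two types.

\emph{Type I}: $\sigma(0)=a\ne0$. Put $y=x+\rho_{\theta_0}\lambda_{\sigma^{-1}(0)}$. Then
\begin{equation}\label{typeI}
x+t_\sigma=y+t'-\rho_{\theta_a}\lambda_a,
\end{equation}
where $t'$ is bounded and depends only on the angles other than $\theta_0$ and $\theta_a$. The pair $(y,\theta_0)$ has a bounded density, and $n_Z(x,\theta_0)=n_Z(y,\theta_0)$ for every $Z$.

\emph{Type II}: $\sigma(0)=0$. Then $t_\sigma=\sum_{l\ge1}\rho_{\theta_l}w_l$, where $w_l=\lambda_{\sigma^{-1}(l)}-\lambda_l$. At least two of these vectors, say $w_l$ and $w_{l'}$, are nonzero. Since $0<|\theta_l-\theta_{l'}|\le(2k+1)\varepsilon$, the vectors $\rho_{\theta_l}w_l$ and $\rho_{\theta_{l'}}w_{l'}$ are never parallel if $\varepsilon$ is small. So $(\theta_1,\dots,\theta_k)\mapsto t_\sigma$ is a submersion. Thus $t_\sigma$ has a smooth compactly supported density $p_\sigma$, and it is independent of $(x,\theta_0)$.

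Fix such an $\varepsilon$, and fix a disc $B$ that contains all possible values of $y$. Put
\[
R_j=\exp\big((1+\eta)^j\big),\qquad Z_j=\Sigma\cap\{R_j\le|z|<R_{j+1}\},\qquad m_j=|Z_j|.
\]
Let $j_0$ be large, so that in particular $\sum_{i\ge j_0}m_i\le1$. Put $\Sigma_0=\Sigma\cap B_{R_{j_0}}$ and
\[
n^0(x,\theta)=\sum_{\lambda\notin A}\one_{\Sigma_0}(x+\rho_\theta\lambda).
\]
Then $n^0\le n^A\le n^0+\sum_{i\ge j_0}n_{Z_i}$. For $j\ge j_0$, the points $x+\rho_{\theta_0}\lambda_l$ do not lie in $Z_j$, so $n_{Z_j}(x,\theta_0)\le n^A(x,\theta_0)$. By \eqref{partner},
\begin{equation}\label{main}
\E\,n_{Z_j}(x,\theta_0)\le\sum_{\sigma\ne\mathrm{id}}\E\Big[n_{Z_j}(x,\theta_0)\Big(n^0+\sum_{i\ge j_0}n_{Z_i}\Big)\big(x+t_\sigma,\theta_{\sigma(0)}\big)\Big].
\end{equation}

\textbf{Step 3}: \emph{The left side and the terms with $n^0$.} For smooth $G$ supported in a fixed compact set,
\begin{equation}\label{equi}
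\iint G\,n_{Z_j}\,dx\,d\theta=m_j\iint G\,dx\,d\theta+O\big(\|G\|_{C^4}R_j^{-1/2}\big).
\end{equation}
Indeed, let $\widehat G$ be the Fourier transform in $x$. By Poisson summation, the left side equals
\[
\int_{Z_j}\sum_{\lambda\in\Z^2}\int\widehat G(\rho_\theta\lambda,\theta)\,e(z\cdot\rho_\theta\lambda)\,d\theta\,dz.
\]
For $\lambda\ne0$, the amplitude and its derivative in $\theta$ are $O(\|G\|_{C^4}|\lambda|^{-3})$. By van der Corput's lemma, the inner integral is $O(\|G\|_{C^4}|\lambda|^{-3}|z|^{-1/2})$. This proves \eqref{equi}. In particular, the left side of \eqref{main} is $m_j+O(R_j^{-1/2})$.

Let $M_\sigma(x,\theta_0)$ be the conditional expectation of $n^0(x+t_\sigma,\theta_{\sigma(0)})$ given $(x,\theta_0)$. Only finitely many $\lambda$ contribute to it. We claim that
\begin{equation}\label{near}
\E\big[n_{Z_j}(x,\theta_0)M_\sigma\big]=m_j\,\E M_\sigma+O_{j_0}\big(R_j^{-1/20}\big).
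\end{equation}
In Type II, $M_\sigma$ is smooth because $p_\sigma$ is, so \eqref{near} follows from \eqref{equi}.

In Type I, \eqref{typeI} shows that $M_\sigma=V(y)$, where $V$ is a finite sum of functions
\[
y\longmapsto\E\,\one_{\Sigma_0}\big(y+t'+\rho_{\theta_a}(\lambda-\lambda_a)\big),\qquad\lambda\notin A.
\]
Since $\lambda\ne\lambda_a$, the law of $\rho_{\theta_a}(\lambda-\lambda_a)$ has Fourier transform $O(|\xi|^{-1/2})$. Thus $V$ is bounded and belongs to the Sobolev space $H^{1/2}(\R^2)$. Its mollification $V_\delta$ at scale $\delta$ satisfies $\|V-V_\delta\|_2\lesssim\delta^{1/2}$ and $\|V_\delta\|_{C^4}\lesssim\delta^{-4}$. Proposition \ref{bilinear}, with $Z=Z'=Z_j$, gives $\|T\one_{Z_j}\|_{L^2(B)}\lesssim1$. Hence
\[
\E\big[n_{Z_j}(y,\theta_0)\,|V-V_\delta|(y)\big]\lesssim\int_BT\one_{Z_j}\,|V-V_\delta|\lesssim\delta^{1/2},
\]
and also $\E|V-V_\delta|(y)\lesssim\delta^{1/2}$. Applying \eqref{equi} to $V_\delta$ with $\delta=R_j^{-1/10}$ proves \eqref{near}.

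By \eqref{quarter} and \eqref{near}, the terms of \eqref{main} containing $n^0$ total at most $m_j/4+O_{j_0}(R_j^{-1/20})$.

\textbf{Step 4}: \emph{The terms with $n_{Z_i}$.} The constants in this step do not depend on $j_0$. In Type II, the conditional expectation of $n_{Z_i}(x+t_\sigma,\theta_0)$ given $(x,\theta_0)$ is
\[
\int_{Z_i}\sum_{\lambda\in\Z^2}p_\sigma(z-x-\rho_{\theta_0}\lambda)\,dz\lesssim m_i.
\]
So the corresponding term of \eqref{main} is $O(m_im_j+m_iR_j^{-1/2})$.

In Type I, we have $n_{Z_i}(x+t_\sigma,\theta_a)=n_{Z_i-t'}(y,\theta_a)$ by \eqref{typeI}, and $Z_i-t'\subseteq\mathcal A(R_i)$. Condition on $t'$ and integrate in $\theta_0$ and $\theta_a$. By Proposition \ref{bilinear}, the term is at most a constant times
\[
\sup_{t'}\int_BT\one_{Z_j}\cdot T\one_{Z_i-t'}\lesssim m_im_j+R_{\max(i,j)}^{-c}+\one_{|i-j|\le4}\,(m_im_j)^{9/16}.
\]
Here we used $(1+\eta)^{-5}<1-4\eta$.

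\textbf{Step 5}: \emph{Iteration.} Summing over $i$ and $\sigma$ in \eqref{main}, we obtain
\[
m_j\le\frac{m_j}4+Cm_j\sum_{i\ge j_0}m_i+C\max_{|i-j|\le4}m_i^{9/8}+O_{j_0}\big(R_j^{-c'}\big),
\]
where $c'>0$ and $C$ do not depend on $j_0$. Fix $j_0$ so large that $C\sum_{i\ge j_0}m_i\le1/4$. The first two terms can then be absorbed into the left side. Put $m_j^*=\sup_{i\ge j}m_i$. Since $m_j^*\to0$, there is $j_1$ such that $m^*_{j_1-4}<1$ and
\[
m_j^*\le\tfrac12\big(m_{j-4}^*\big)^{11/10}+\tfrac12R_j^{-c'/2}\qquad(j\ge j_1).
\]
Choose $0<\alpha_0\le c'/2$ such that $m_j^*\le R_j^{-\alpha_0}$ for $j_1-4\le j<j_1$. Since $(1+\eta)^4<11/10$, we have $R_{j-4}^{11/10}\ge R_j$. By induction, $m_j^*\le R_j^{-\alpha_0}$ for all $j\ge j_1$. Summing over $j$ proves the proposition with $\alpha=\alpha_0/(1+\eta)$.
\end{proof}

\subsection{Completion of the proof}\label{end}

\begin{proof}[Proof of Theorem \ref{functions}]
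Suppose that $f\ne0$.

\textbf{Case 1}: $d\ge3$.

Take $\Sigma$ from Lemma \ref{translates} with $a=0$. Let $h$ be a Steinhaus function of level $0$ that vanishes outside $\Sigma$. For a Schwartz function $g$, define $G(s)=0$ for $s\le0$ and
\[
G(s)=\frac12s^{d/2-1}\int_{S^{d-1}}\widehat h(\sqrt s\,\omega)\,\overline{\widehat g(\sqrt s\,\omega)}\,d\omega\qquad(s>0).
\]
The function $G$ is continuous and rapidly decreasing. Every positive integer congruent to $1$ modulo $8$ is a sum of three squares, so $G$ vanishes on $1+8\Z$ by \eqref{zeros}.

We have $\int G(s)e(ts)\,ds=\langle U_th,g\rangle$, where $U_t$ is the Fourier multiplier $e(t|\xi|^2)$. For $t\ne0$, the operator $U_t$ is convolution with a function of modulus $|2t|^{-d/2}$. As $d\ge3$, Poisson summation applies to $G$ and gives
\[
0=\sum_{k\in\Z}e(-k/8)\langle U_{k/8}h,g\rangle.
\]
Therefore $h=W*h$ for a bounded function $W$ that does not depend on $h$. It follows that $h$ is bounded and is a fixed point of the Hilbert--Schmidt operator on $L^2(\Sigma)$ with kernel $W(x-y)$. These fixed points form a finite-dimensional space, contrary to Lemma \ref{translates}.

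\textbf{Case 2}: $d=2$, $f\in L^2$ and $|\Sigma_f\setminus B_R|=O(R^{-\alpha})$.

Take $\Sigma$ from Lemma \ref{translates} with $a=\alpha/2$. The functions $h$ provided by that lemma lie in $L^2(\Sigma)$. Averaging their tiling equations over $\theta$ gives $h=-Th$. It therefore suffices to prove that $\one_\Sigma T\one_\Sigma$ is compact on $L^2$.

Write $T=\sum_NT_N$, where the kernel of $T_N$ is that of $T$ multiplied by $\psi(|x|^2/N)$. The multiplier of $T_N$ is continuous and tends to $0$ at infinity. So $\one_\Sigma T_N\one_\Sigma$ is a norm limit of Hilbert--Schmidt operators. We show that the norms of these compact operators are summable.

Let $\widetilde T_N$ be convolution with $\psi(|x|^2/N)\sum_n\delta(|x|^2-n)$, and let $\Sigma_N=\Sigma\setminus B_{\sqrt N/3}$. Then $|\Sigma_N|\lesssim N^{-a/2}$. Of two points of $\Sigma$ at distance at least $\sqrt{N/2}$, one lies in $\Sigma_N$. The kernels are positive and symmetric, and $r(n)\lesssim_\epsilon n^\epsilon$. Hence
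\[
\|\one_\Sigma T_N\one_\Sigma\|\lesssim_\epsilon N^\epsilon\,\|\one_{\Sigma_N}\widetilde T_N\one_\Sigma\|.
\]
By \eqref{poisson}, the kernel of $\widetilde T_N$ is $\psi(|x|^2/N)\sum_{t\in\Z}e(t|x|^2)$. Split this sum at $|t|=K=N^{a/8}$. The terms with $|t|\le K$ give an operator of Hilbert--Schmidt norm $O(K|\Sigma_N|^{1/2}|\Sigma|^{1/2})=O(N^{-a/8})$. By Lemma \ref{high}, the others give an operator of norm $O(K^{-c(a/8)})$. For small $\epsilon$, we conclude that $\|\one_\Sigma T_N\one_\Sigma\|$ is bounded by a constant times a negative power of $N$. So $\one_\Sigma T\one_\Sigma$ is compact.

\textbf{Case 3}: $d=2$ and $f\ge0$.

The level of $f$ is $\int f>0$, and we may normalize it to be $1$. Then $f\le1$ almost everywhere, so $f\in L^2$. By Proposition \ref{decay}, $f$ satisfies the hypotheses of Case 2, which have just been shown to be impossible.
\end{proof}

\end{document}
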